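\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{lemma}{Lemma}
\newtheorem{theo}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{prop}{Proposition}
\newcounter{ndef}
\newcommand{\defi}{\medskip\stepcounter{ndef}\noindent\textbf{Definition \thendef\ }}
\newcommand{\pf}{\noindent\textbf{Proof\ }}
\newcommand{\fin}{\hfill$\Box$\medskip}
\newcommand{\hh}{\widehat{h}}
\newcommand{\ess}{\hat{\mu}^{\mathrm{ess}}}
\newcommand{\adeg}{\widehat{\deg}\,}
\newcommand{\ov}{\overline}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\begin{document}

\title{An absolute lower bound for the height of hypersurfaces
of abelian varieties of C.M. type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Heights of projective varieties of any dimension were constructed by Philippon
\cite{phi} and by Bost, Gillet and Soul\'e \cite{BGS}. On an abelian variety with
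an ample symmetric line bundle $L$, Tate's limit process turns them into a
canonical height $\hh_L$. By the work of Zhang \cite{Z2} and David--Philippon
\cite{DP1}, this height vanishes exactly on torsion subvarieties, that is, on
translates of abelian subvarieties by torsion points. The next question is how
small its non-zero values can be. Ratazzi \cite{Rat} extracts the following
prediction from \cite{DP1}.

\begin{conj}[David--Philippon]\label{c1}
Let $A$ be an abelian variety over a number field $k$ and $L$ an ample symmetric
line bundle. Let $V\subsetneq A$ be a $k$-irreducible subvariety which is not a
union of torsion subvarieties, and let $t$ be the dimension of the smallest
algebraic subgroup containing $V$. Then
\[\frac{\hh_L(V)}{\deg_LV}\geq c(A,L)(\deg_LV)^{-1/(t-\dim V)},\qquad c(A,L)>0.\]
\end{conj}

\subsection{Degree and height}

For a subvariety $V$ of pure dimension $d$ we have $\deg_LV=L^d\cdot V$ and
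$\hh_L(V)=\ov L^{\,d+1}\cdot V$, where $\ov L$ carries its canonical metrics.
Arithmetic degrees and intersection numbers are always divided by the degree of
the base field over $\Q$.

\defi An abelian variety $A$ is \emph{of C.M. type} if
$\mathrm{End}(A_{\ov k})\otimes\Q$ contains a product of number fields of total
degree $2\dim A$. Equivalently, the endomorphism algebra of each simple factor
$B$ of $A_{\ov k}$ is a C.M. field of degree $2\dim B$.

\defi The \emph{essential minimum} $\ess_L(V)$ is the infimum of the real numbers
$\eta$ such that the points of height at most $\eta$ are Zariski dense in $V$.

\medskip
\noindent Zhang's theorem on successive minima \cite{Z1} gives
\begin{equation}\label{zhang}
\frac{\hh_L(V)}{d+1}\leq \deg_L(V)\,\ess_L(V)\leq \hh_L(V).
\end{equation}

\subsection{Results}

From now on $g=\dim A$ and $V$ is a $k$-irreducible hypersurface. We write $W$
for a geometric component of $V$, $G_W$ for its stabilizer, and $s=\dim G_W$.
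Conjecture \ref{c1} becomes:

\begin{conj}\label{c2}
If $V$ is not a union of torsion subvarieties, then $\hh_L(V)\geq c(A,L)$.
\end{conj}

\noindent Our starting point is the main theorem of \cite{Rat}.

\begin{theo}[Ratazzi]\label{t1}
Let $A$ be of C.M. type and let $V$ be as in Conjecture \ref{c2}, of degree at
least $3$. Put $\delta=1$ if $g-s=1$ and $\delta=0$ otherwise. Then
\[\hh_L(V)\geq\deg_L(V)\,\ess_L(V)\geq
c(A,L)\frac{(\log\log\deg_LV)^{1+2\delta}}{(\log\deg_LV)^{2+\delta}}.\]
\end{theo}

\noindent The case $g-s=1$ is the one where $W$ is a translate of an abelian
subvariety. For $g-s\geq2$ there are also bounds that ignore the field of
definition. The bound of David--Philippon \cite{DP2} loses a power of the degree.
That of Galateau \cite{Gal}, which covers C.M. varieties, loses a power of its
logarithm. In both the constant depends on $A$. For the theta divisor of a
Jacobian of dimension $2$, a recent theorem of Wilms \cite{W2} amounts to
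$\hh_L(V)>\frac1{20}\deg_LA$.

We prove Conjecture \ref{c2} for $A$ of C.M. type and $g-s\geq 2$, with a
constant that is absolute and close to the best possible. It depends neither on
$k$, nor on $A$, nor even on the dimension of $A$.

\begin{theo}\label{main}
Let $A/k$ be an abelian variety of C.M. type and $L$ an ample symmetric line
bundle. Let $V$ be a $k$-irreducible hypersurface with $\nu$ geometric
components and with $g-s\geq2$. Then
\[\hh_L(V)\geq\frac{\nu}{40}\deg_LA,\qquad
\deg_L(V)\,\ess_L(V)\geq\frac{\nu}{40\,g}\deg_LA.\]
If some simple factor occurs at least twice in $A_{\ov k}/G_W$ up to isogeny,
then $40$ can be replaced by $12$. This always holds when $A_{\ov k}$ is
isogenous to a power of an elliptic curve.
\end{theo}

\noindent The next statement shows how much room is left.

\begin{prop}\label{opt}
For every $g\geq2$ there is a C.M. pair $(A,L)$ of dimension $g$ containing
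geometrically irreducible hypersurfaces $W$ of arbitrarily large degree, with
$g-s=2$, such that
\[\hh_L(W)=c\deg_LA,\qquad \deg_L(W)\,\ess_L(W)\leq\frac{2c}{g}\deg_LA,\]
where $c=0.0538\ldots$ There are also such examples with $A$ isogenous to a power
of an elliptic curve and $c=0.0866\ldots$
\end{prop}

\noindent So in the height bound the constant $1/40$ is optimal up to a factor
less than $2.2$, and $1/12=0.0833\ldots$ is optimal up to $4\%$. The factor $1/g$
in the bound for the essential minimum cannot be removed.

The bound for the essential minimum says that the small points of $W$ are not
dense. We can also bound the degree of a divisor that contains them.

\begin{theo}\label{count}
Let $(A,L)$ be as in Theorem \ref{main}. There is a constant $C(A,L)$ with the
following property. If $W\subset A_{\ov k}$ is an irreducible hypersurface with
$g-s\geq2$, then the points $x\in W(\ov k)$ satisfying
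\[\hh_L(x)\leq\frac{\deg_LA}{40\,g\deg_LW}\]
lie on an effective divisor of $W$ of degree at most
\[C(A,L)(\deg_LW)^2\log(2\deg_LW).\]
\end{theo}

\noindent For $g=2$ this bounds the number of such points. The examples of
Proposition \ref{opt} show that the exponent $2$ is optimal.

We do not prove all of Conjecture \ref{c2} for C.M. varieties. The case $g-s=1$
is Lehmer's problem on an elliptic quotient of $A$. There Theorem \ref{t1} is
Laurent's bound \cite{Lau}, and we do not improve it. That case does not occur
when $A_{\ov k}$ has no elliptic factor.

\medskip
The proof of Theorem \ref{main} uses no transcendence construction. We apply the
arithmetic Hodge index theorem on $W$ and on $W\times W$ to a class of degree
zero. Its self-intersection is an explicit multiple of the height of $W$.
Perturbing its metric by a function of the Gauss map gives a gain, and the cost
of the perturbation is controlled by the degree of that map.

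These ingredients have a history. Zhang \cite{Z1} used additional
N\'eron--Severi classes to prove that heights are positive. Wilms applied the
index theorem to powers of a curve \cite{W1}, and used the Gauss map to build
test functions for the Zhang--Kawazumi invariant \cite{W2}. Computing the energy
of spherical coordinates from a degree goes back to Yang--Yau \cite{YY}.

What makes our constant independent of the dimension is the use of complex
multiplication. It splits the class of $W$ into \emph{real} nef classes of rank
one. Intersecting with all but two of them cuts $W$ by the leaves of a linear
foliation of dimension two. These leaves are in general not algebraic, but every
intersection number is the same as on an abelian surface.

Theorem \ref{count} is then deduced from the height bound by Bost's slope method
\cite{Bost}.

\section{Mahler measure and real endomorphisms}

In this section $A$ is of C.M. type and has dimension $n$. We work over a totally
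imaginary number field $K$, which we enlarge freely. By Serre--Tate \cite{ST} we
may assume that $A$ extends to an abelian scheme $\mathcal A$ over
$\mathcal O_K$. A place $v$ has weight $w_v=[K_v:\Q_v]/[K:\Q]$, so that
$\sum_{v\mid\infty}w_v=1$. For $v\mid\infty$ we fix one corresponding embedding
and write $A_v$ for the resulting complex torus.

A line bundle $M$ rigidified at the origin has a canonical hermitian extension
$\ov M$ to $\mathcal A$. It is the one that is isometrically rigidified and has
translation invariant curvature. We put $dd^c=\frac i\pi\partial\ov\partial$, so
that $dd^c\log|z|=\delta_0$. For a real function $f$ we write
\[|df|^2=\frac i\pi\,\partial f\wedge\ov\partial f,\]
which is a non-negative $(1,1)$-form.

\subsection{The Mahler measure of a divisor}

\defi Let $W$ be an effective divisor, defined by a section $\theta$ of
$M=\mathcal O(W)$. Its \emph{Mahler measure} is $m(W)=\sum_vw_vm_v$, where
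\[m_v=\int_{A_v}\log\|\theta\|_v\,dx\quad(v\mid\infty),\qquad
m_v=\log\sup\|\theta\|_v\quad(v\nmid\infty),\]
and $dx$ is the Haar probability measure.

\medskip
\noindent At a finite place, $m_v$ only records the order of $\theta$ along the
special fibre. By the product formula, $m(W)$ depends only on $W$. Formulas like
(\ref{i3}) below are classical, see \cite{CLT}.

\begin{lemma}\label{mahler}\
\begin{enumerate}
\item\label{i1} If $\phi:B\to A$ is a surjective homomorphism of C.M. varieties,
then $m(\phi^*W)=m(W)$.
\item\label{i2} For $x\in A(\ov K)$ we have $m(W-x)=m(W)+\hh_M(x)$.
\item\label{i3} For symmetric line bundles $Q_1,\dots,Q_n$ on $A$,
\[\ov Q_1\cdots\ov Q_n\cdot W=m(W)\,(Q_1\cdots Q_n).\]
In particular $\hh_L(W)=m(W)\deg_LA$.
\item\label{i4} Suppose that $M$ is symmetric. For symmetric line bundles
$Q_1,\dots,Q_{2n-1}$ on $A^2$,
\[\ov Q_1\cdots\ov Q_{2n-1}\cdot(W\times W)
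=m(W)\,\bigl(Q_1\cdots Q_{2n-1}\cdot(M\boxtimes M)\bigr).\]
\end{enumerate}
\end{lemma}

\pf For (\ref{i1}), note that $\phi$ respects canonical metrics, sends Haar
measure to Haar measure, and is surjective on special fibres.

For (\ref{i2}), let $t_x$ be the translation by $x$. The canonical extension of
$t_x^*M$ is $t_x^*\ov M\otimes(x^*\ov M)^{-1}$, and $\adeg x^*\ov M=\hh_M(x)$.

For (\ref{i3}), we first have $\ov Q_1\cdots\ov Q_n\cdot\ov M=0$. Indeed, by
linearity we may suppose $M$ symmetric or antisymmetric. Then $[2]^*$ multiplies
this number by $\deg[2]=2^{2n}$, and also by $2^{2n+2}$ or $2^{2n+1}$. Now compute
the same number with the section $\theta$. Its divisor on $\mathcal A$ is the
closure $\mathcal W$ of $W$ plus a combination of whole fibres, and the product of
the curvature forms is a multiple of $dx$. This gives
\[0=\ov Q_1\cdots\ov Q_n\cdot W-(Q_1\cdots Q_n)\sum_vw_vm_v.\]

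For (\ref{i4}), write $Q$ for the product of the $Q_i$ and $p_1,p_2$ for the
projections. Use the section $p_2^*\theta$ on $\mathcal W\times\mathcal A$. Its
divisor is the flat scheme $\mathcal W\times\mathcal W$ plus the same combination
of whole fibres as before. At an infinite place, the product of the curvature
forms defines a measure on $W_v\times A_v$. The image of this measure under $p_2$
is translation invariant, hence is a multiple of $dx$. Therefore
\[\ov Q\cdot p_2^*\ov M\cdot(W\times A)
=\ov Q\cdot(W\times W)-m(W)\,(Q\cdot p_1^*M).\]
By (\ref{i1}) and (\ref{i3}), the left side equals $m(W)\,(Q\cdot p_2^*M)$.\fin

\subsection{Real endomorphisms}

Let $M$ be ample and symmetric, and put $\chi=M^n/n!$. Give
$R=\mathrm{End}(A_{\ov K})\otimes\R$ the Rosati involution of $M$. We use the
following standard facts \cite[\S\S20--21]{Mum}.

The space $\mathrm{NS}(A_{\ov K})\otimes\R$ is identified with the set of
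self-adjoint $q\in R$. We write $[q]$ for the class of $q$, so that $[1]=M$. For
$v\mid\infty$, the algebra $R$ acts faithfully and $\C$-linearly on the tangent
space of $A_v$. The involution becomes the adjoint for the Riemann form
$\langle\ ,\ \rangle$ of $M$. The class $[q]$ has hermitian form
$\langle qz,z\rangle$, and it is nef if and only if this form is semipositive.
The same holds on $A^2$, with $2\times2$ matrices over $R$.

A rational class has a unique symmetric representative in
$\mathrm{Pic}\otimes\Q$, and we give it the canonical metrics. Curvature forms and
arithmetic intersection numbers extend to real classes by multilinearity. So do
parts (\ref{i3}) and (\ref{i4}) of Lemma \ref{mahler}.

\begin{lemma}\label{idem}
There are orthogonal self-adjoint idempotents $e_1,\dots,e_n\in R$, with sum $1$,
each of complex rank one on the tangent space of every $A_v$. If $A$ has a
repeated simple factor, they can be chosen so that there are self-adjoint
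$q_1,q_2,q_3\in R$ with
\begin{equation}\label{pauli}
q_aq_b+q_bq_a=2\delta_{ab}(e_1+e_2).
\end{equation}
\end{lemma}

\pf Write $A\sim\prod B_i^{r_i}$, with the $B_i$ simple and pairwise
non-isogenous. Then $R\simeq\prod\mathrm{Mat}_{r_i}(\C)^{\dim B_i}$. Since the
involution is positive, the isomorphism can be chosen to carry it to the
conjugate transpose. Take for the $e_j$ the diagonal matrix units. There are
$\sum r_i\dim B_i=n$ of them. They act as non-zero orthogonal projectors on a
space of dimension $n$, so each has rank one. If some $r_i\geq2$, take $e_1,e_2$
in the same matrix factor, and let the $q_a$ be the Pauli matrices of the
corresponding $2\times2$ block.\fin

\section{Data}

\subsection{Situation}

The heart of the paper is the following statement.

\begin{prop}\label{core}
Let $A$ be of C.M. type and let $W$ be a geometrically irreducible hypersurface
with $\dim A/G_W\geq2$. Then $m(W)>0.0253$. If $A/G_W$ has a repeated simple
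factor, then $m(W)\geq1/12$.
\end{prop}

\noindent The divisor $W$ is the pull-back of its image in $A/G_W$, and this
quotient is again of C.M. type. By Lemma \ref{mahler}(\ref{i1}) we may therefore
assume that $G_W$ is trivial. Then $M=\mathcal O(W)$ is ample \cite[\S6]{Mum}, so
$W=W_0-x$ with $M_0=\mathcal O(W_0)$ ample and symmetric. Lemma
\ref{mahler}(\ref{i2}) gives $m(W)=m(W_0)+\hh_{M_0}(x)\geq m(W_0)$.

Until Proposition \ref{core} is proved, we thus assume that $\dim A=n\geq2$, that
$G_W$ is trivial, and that $M=\mathcal O(W)$ is ample and symmetric. We put
$m=m(W)$. We apply Lemma \ref{idem} \emph{to this polarization $M$}, and set
\[S=[e_3]\cdots[e_n].\]
This is a product of $n-2$ nef real classes, empty if $n=2$.

\subsection{Choice of the test functions}

Fix $v\mid\infty$; we often omit it from the notation. Choose orthonormal
coordinates $z_1,\dots,z_n$ on the tangent space, adapted to the $e_j$. Put
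\[\omega_j=\frac i2\,dz_j\wedge d\ov z_j,\qquad\alpha=\omega_1+\omega_2,\qquad
\Omega=\omega_3\wedge\dots\wedge\omega_n.\]
The curvature forms of $[e_j]$, $M$ and $S$ are $\omega_j$, $\sum\omega_j$ and
$\Omega$. Moreover $\int_{A_v}\omega_1\wedge\dots\wedge\omega_n=\chi$. Hence
\begin{equation}\label{mass}
\int_{W_v}\alpha\wedge\Omega=M\cdot S\cdot W=2\chi.
\end{equation}

The derivatives $\partial_1\theta$ and $\partial_2\theta$ are well defined
sections of $M|_{W_v}$. They are linearly independent. Otherwise a non-zero
constant vector field would be tangent to $W_v$, and its flow would lie in $G_W$.

Let $U\subset W_v$ be the open set where these two sections do not both vanish.
It is smooth and Zariski dense. The equations $dz_3=\dots=dz_n=0$ define a
foliation of $U$ by curves, which we call the \emph{leaves}. Their tangent
direction in the $(z_1,z_2)$-plane is the holomorphic map
\[\gamma=[\partial_2\theta:-\partial_1\theta]:U\longrightarrow\mathbb P^1(\C).\]
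Let $\tau=(\tau_1,\tau_2)$ be a unit vector representing $\gamma$. Define
$u=(u_1,u_2,u_3)$ by
\[u_1+iu_2=2\ov\tau_1\tau_2,\qquad u_3=|\tau_1|^2-|\tau_2|^2.\]
Thus $u$ is $\gamma$ followed by the usual conformal identification of
$\mathbb P^1(\C)$ with the unit sphere $S^2\subset\R^3$. By (\ref{mass}),
\[\mu=\frac1{2\chi}\,\alpha\wedge\Omega\]
is a probability measure on $U$. For a $(1,1)$-form $\beta$ on $U$, the product
$\beta\wedge\Omega$ depends only on the restriction of $\beta$ to the leaves.

\begin{lemma}\label{energy}
For every $a\in\R^3$,
\[\int_U|d(a\cdot u)|^2\wedge\Omega\leq\frac83\,\chi\,|a|^2.\]
\end{lemma}

\pf We may take $|a|=1$. Then $|d(a\cdot u)|^2=\gamma^*\beta$, where $\beta$ is
the corresponding non-negative form on the sphere. Its mass is
\[\frac1{2\pi}\int_{S^2}|\nabla(a\cdot u)|^2
=\frac1{2\pi}\int_{S^2}\bigl(1-(a\cdot u)^2\bigr)=\frac43.\]
Each fibre $\gamma^{-1}(t)$ lies in the divisor of a non-zero section of
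$M|_{W_v}$. Since $\Omega\geq0$, formula (\ref{mass}) gives
$\int_{\gamma^{-1}(t)}\Omega\leq2\chi$. Integrate this inequality against
$\beta$.\fin

\section{The index lemma}

We use the arithmetic Hodge index theorem of Faltings, Hriljac and Moriwaki, in
the form proved by Yuan and Zhang \cite{YZ}:

\begin{quote}\itshape
Let $Y$ be a normal, geometrically integral projective variety of dimension
$d\geq1$ over a number field. Let $\ov N$ be an integrable adelic $\Q$-line
bundle, and let $\ov Q_1,\dots,\ov Q_{d-1}$ be nef adelic $\Q$-line bundles with
each $Q_i$ big. If $N\cdot Q_1\cdots Q_{d-1}=0$, then
$\ov N^2\cdot\ov Q_1\cdots\ov Q_{d-1}\leq0$.
\end{quote}

\noindent We need a version for real classes that are not big, and for functions
defined only on an open set. Let $X=W^r\subset A^r$ with $r\in\{1,2\}$. Put
$d=\dim X$ and $H=M^{\boxtimes r}$.

\begin{lemma}\label{index}
Let $Q=Q_1\cdots Q_{d-1}$ be a product of nef real classes on $A^r$, with
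curvature form $\Xi$. Let $N$ be a real class. Assume that
\[N\cdot Q\cdot X=0,\qquad H\cdot Q\cdot X>0.\]
For each $v\mid\infty$, let $f_v$ be a bounded smooth real function on $U_v^r$
with $\int|df_v|^2\wedge\Xi<\infty$. Then
\[\sum_{v\mid\infty}w_v\int_{U_v^r}\bigl(2f_v\,c_1(\ov N)-|df_v|^2\bigr)\wedge\Xi
\ \leq\ -\ov N^2\cdot\ov Q\cdot X.\]
\end{lemma}

\pf Suppose first that each $f_v$ has compact support in $U_v^r$. It then extends
to a smooth function on $A_v^r$ vanishing on $X_v\setminus U_v^r$. Suppose also
that all classes are rational and that the $Q_i$ are ample. With their canonical
metrics, the $\ov Q_i$ are nef. Multiply the metric of $\ov N$ at $v$ by
$e^{-f_v}$ and apply the index theorem on the normalization of $X$. We obtain
\[\ov N^2\cdot\ov Q\cdot X+\sum_{v\mid\infty}w_v
\int\bigl(2f_v\,c_1(\ov N)+f_v\,dd^cf_v\bigr)\wedge\Xi\leq0,\]
and Stokes' formula gives the claim.

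For real classes, take ample rational $Q_i'\to Q_i$ and rational $N'\to N$.
Replace $N'$ by $N'-\frac{N'\cdot Q'\cdot X}{H\cdot Q'\cdot X}H$. By the two
hypotheses, this class still tends to $N$. Both sides of the inequality are
continuous in the classes, so we can pass to the limit.

It remains to remove the support condition. Choose a section $t$ of a power
$H^{\otimes b}$ on $A_v^r$, with $\|t\|\leq1$, which vanishes on
$X_v\setminus U_v^r$ but not on all of $X_v$. Put $\psi=\log\|t\|$ and
$\psi_T=\max(\psi,-T)$. Then $dd^c\psi_T+b\,c_1(\ov H)\geq0$. Integrating by parts
on a resolution of $X_v$, we get
\[\int|d\psi_T|^2\wedge\Xi
\leq\int(-\psi_T)\bigl(dd^c\psi_T+b\,c_1(\ov H)\bigr)\wedge\Xi
\leq Tb\,(H\cdot Q\cdot X).\]
Fix a smooth function $\kappa:\R\to[0,1]$, equal to $0$ on $(-\infty,-1]$ and to
$1$ on $[-\frac12,\infty)$. The functions $\kappa_T=\kappa(\psi/T)$ have compact
support in $U_v^r$ and tend to $1$ almost everywhere. By the last inequality,
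$\int|d\kappa_T|^2\wedge\Xi=O(1/T)$. As $f_v$ is bounded and has finite energy,
\[\int|d(\kappa_Tf_v-f_v)|^2\wedge\Xi\longrightarrow0.\]
Apply the case already proved to $\kappa_Tf_v$ and let $T\to\infty$.\fin

\section{Two inequalities}

Let $q\in R$ be self-adjoint, of trace zero, with $q^2=e_1+e_2$. It acts on the
$(z_1,z_2)$-plane with eigenvalues $1$ and $-1$, and it vanishes on the orthogonal
complement. Hence $u_q=\langle q\tau,\tau\rangle$ has the form $a\cdot u$, with
$a$ a unit vector depending on $v$. Put
\[\sigma(q)=\sum_{v\mid\infty}w_v\int_{U_v}u_q^2\,\mu.\]
The basic example is $q=e_1-e_2$, for which $u_q=u_3$.

\begin{prop}\label{one}
We have $m\geq\frac34\,\sigma(q)^2$.
\end{prop}

\pf Apply Lemma \ref{index} with $X=W$, $Q=S$ and $N=[q]$. Diagonalizing $q$ at
one place gives $N\cdot S\cdot W=0$ and $N^2\cdot S=-2\chi$. Together with
(\ref{mass}), this checks the hypotheses. Lemma \ref{mahler}(\ref{i3}) gives
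\[-\ov N^2\cdot\ov S\cdot W=2\chi m.\]
On the leaves $c_1(\ov N)=u_q\alpha$, so $c_1(\ov N)\wedge\Omega=2\chi u_q\,\mu$.
Take $f_v=c\,u_q$ with $c\geq0$. By Lemma \ref{energy},
\[4c\,\chi\,\sigma(q)-\frac83c^2\chi\leq2\chi m.\]
Choose $c=\frac34\sigma(q)$.\fin

For $q=e_1-e_2$ this says little when the Gauss map stays near the equator
$u_3=0$. If $A$ is simple, there is no other choice of $q$ up to sign. We treat
this situation on $W\times W$.

\begin{prop}\label{two}
Put $\sigma=\sigma(e_1-e_2)$. Then $m\geq\frac3{64}(1-\sigma)^3$.
\end{prop}

\pf Objects on the second factor of $A^2$ carry a prime. For $j=1,2$, let $P_j$ be
the class of the matrix
$\bigl(\begin{smallmatrix}0&e_j\\e_j&0\end{smallmatrix}\bigr)$. Its curvature is
\[\pi_j=\frac i2\bigl(dz_j\wedge d\ov z_j'+dz_j'\wedge d\ov z_j\bigr),\]
and
\begin{equation}\label{rules}
\pi_j^2=-2\,\omega_j\wedge\omega_j',\qquad
\pi_j\wedge\omega_j=\pi_j\wedge\omega_j'=0.
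\end{equation}
Let $\{j,l\}=\{1,2\}$ and $\varepsilon=\pm1$. The class
$D=[e_j]+[e_j]'+\varepsilon P_j$ has hermitian form $|z_j+\varepsilon z_j'|^2$, so
it is nef. We apply Lemma \ref{index} with
\[X=W\times W,\qquad Q=D\cdot S\cdot S',\qquad N=P_l.\]

\emph{Intersection numbers.} Multiplied by $S\cdot S'$, the class of $X$ is
represented by $\alpha\wedge\alpha'\wedge\Omega\wedge\Omega'$. By (\ref{rules}) we
get $N\cdot Q\cdot X=0$. We also get
$H\cdot Q\cdot X\geq[e_l]\cdot Q\cdot X=\chi^2>0$. Lemma \ref{mahler}(\ref{i4})
gives
\begin{align*}
-\ov N^2\cdot\ov Q\cdot X
&=-m\int_{A_v^2}\pi_l^2\wedge(\omega_j+\omega_j'+\varepsilon\pi_j)
\wedge(\omega_j+\omega_j')\wedge\Omega\wedge\Omega'\\
&=4\chi^2m.
\end{align*}

\emph{Curvature.} Put $F=u_1u_1'+u_2u_2'$. At a point of a product of two leaves,
choose coordinates $\zeta,\zeta'$ with $dz_a=\tau_a\,d\zeta$ and
$dz_a'=\tau_a'\,d\zeta'$ for $a=1,2$. There
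$\pi_l\wedge\omega_j=\pi_l\wedge\omega_j'=0$, while
\[\pi_1\wedge\pi_2
=-2\,\mathrm{Re}(\tau_1\ov\tau_2\ov\tau_1'\tau_2')\,\alpha\wedge\alpha'
=-\frac12F\,\alpha\wedge\alpha'.\]
Hence $c_1(\ov N)\wedge\Xi=-2\varepsilon\chi^2F\,\mu\otimes\mu'$. We take
$f_v=-\varepsilon cF$ with $c\geq0$. Put $\rho_v=\int(u_1^2+u_2^2)\,\mu$. Then
\begin{equation}\label{gain}
\int F^2\,\mu\otimes\mu'=\sum_{a,b\leq2}\Bigl(\int u_au_b\,\mu\Bigr)^2
\geq\frac12\rho_v^2.
\end{equation}

\emph{Energy.} In $|dF|^2\wedge\alpha'\wedge\Omega\wedge\Omega'$, only the
derivatives in the first variable contribute. Apply Lemma \ref{energy} with
$a=(u_1',u_2',0)$, then integrate against $\alpha'\wedge\Omega'=2\chi\mu'$. This
gives
\begin{equation}\label{cost}
\int|dF|^2\wedge\alpha'\wedge\Omega\wedge\Omega'\leq\frac{16}3\chi^2\rho_v.
\end{equation}
The same bound holds with $\alpha$ in place of $\alpha'$. Since
$0\leq c_1(\ov D)\leq2(\alpha+\alpha')$, the energies required in Lemma
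\ref{index} are finite.

Now average the four inequalities given by the choices of $j$ and $\varepsilon$.
The average of the forms $c_1(\ov D)$ is $\frac12(\alpha+\alpha')$. After division
by $\chi^2$, (\ref{gain}) and (\ref{cost}) yield
\[\sum_{v\mid\infty}w_v\Bigl(2c\rho_v^2-\frac{16}3c^2\rho_v\Bigr)\leq4m.\]
Since $|u|=1$, the number $\rho=\sum w_v\rho_v$ equals $1-\sigma$. Also
$\sum w_v\rho_v^2\geq\rho^2$. The choice $c=\frac3{16}\rho$ gives
$\frac3{16}\rho^3\leq4m$.\fin

\section{Conclusion}

\subsection{The lower bound}

\noindent\textbf{Proof of Proposition \ref{core}\ }
If $\sigma\geq0.184$, Proposition \ref{one} gives $m\geq0.02539$. If
$\sigma\leq0.184$, Proposition \ref{two} gives $m\geq\frac3{64}(0.816)^3>0.0254$.

Suppose now that $A$ has a repeated simple factor, and let $q_1,q_2,q_3$ be as in
Lemma \ref{idem}. By (\ref{pauli}), at each infinite place they form an
orthonormal basis of the traceless hermitian operators of the $(z_1,z_2)$-plane,
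for the scalar product $\frac12\mathrm{tr}(qq')$. Hence $\sum_au_{q_a}^2=1$, and so
$\sum_a\sigma(q_a)=1$. One of the three terms is at least $1/3$, and Proposition
\ref{one} gives $m\geq1/12$.\fin

\noindent\textbf{Proof of Theorem \ref{main}\ }
By Lemma \ref{mahler}(\ref{i3}) we have $\hh_L(V)=\nu\,m(W)\deg_LA$. Apply
Proposition \ref{core}, and then (\ref{zhang}) with $d=g-1$.\fin

\subsection{Small points}

We return to the pair $(A,L)$ of the introduction. For an ample line bundle $F$,
let $\ov E(F)$ be the module of sections of $\ov F$ on $\mathcal A$, with the
$L^2$ norms for $dx$. Its rank is $h^0(F)$. When $F$ is symmetric, the formula of
Moret-Bailly and Bost \cite[\S4]{Bost} reads
\begin{equation}\label{slope}
\adeg\ov E(F)=h^0(F)\Bigl(c_A+\frac14\log h^0(F)\Bigr),
\end{equation}
where $c_A$ depends only on $g$ and on the Faltings height of $A$.

A general ample $F$ has the form $t_x^*F_0$ with $F_0$ symmetric. As in the proof
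of Lemma \ref{mahler}(\ref{i2}), one must then subtract $h^0(F)\hh_{F_0}(x)$ from
the right side of (\ref{slope}). So (\ref{slope}) always holds with $\leq$. It
remains an equality when $F$ is a symmetric bundle twisted by a torsion element of
$\mathrm{Pic}^0(A)$.

\medskip
\noindent\textbf{Proof of Theorem \ref{count}\ }
Let $M=\mathcal O(W)$, with its section $\theta$. Let $\lambda_i\geq0$ be the
eigenvalues of the hermitian form of $M$ relative to that of $L$. Their sum is
$\lambda=g\deg_LW/\deg_LA$. We must control the set $\Sigma$ of points of $W$ of
height at most $1/(40\lambda)$. Put $m_0=0.0253$, so that $m(W)>m_0$.

Let $b>\lambda$ be an integer and let $P\in\mathrm{Pic}^0(A)$ be torsion. Put
\[F=L^{\otimes b}\otimes P,\qquad F'=F\otimes M^{-1}.\]
Both are ample. Put $h=h^0(F)$, $h'=h^0(F')$ and $r=h-h'>0$. Since
$h'/h=\prod(1-\lambda_i/b)\geq1-\lambda/b$, we have
\begin{equation}\label{ranks}
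h'/r\geq b/\lambda-1.
\end{equation}

\emph{Choice of $P$.} Let $\Delta_v$ be the norm at $v$ of the top exterior power
of the multiplication map $\theta:E(F')_K\to E(F)_K$. At a finite place the
special fibre is integral, so $\log\Delta_v=h'm_v$. At an infinite place, choose
an orthonormal basis $(f_i)$ of $E(F')_v$ such that the $\theta f_i$ are
orthogonal, and put $B_P=\sum\|f_i\|^2$. Jensen's inequality gives
\[\log\Delta_v=\frac12\sum_i\log\int\|\theta\|^2\|f_i\|^2dx
\geq\int B_P\log\|\theta\|\,dx.\]
The function $B_P$ is independent of the orthonormal basis and has integral $h'$.

Put $F_1=L^{\otimes b}\otimes M^{-1}$. For $y\in A[j]$, take
$P=t_y^*F_1\otimes F_1^{-1}$, which is torsion. Then $B_P(x)=B_{\mathcal O}(x+y)$.
As $j\to\infty$, the average of these functions over $y\in A[j]$ tends uniformly
to $h'$. This holds at each of the finitely many infinite places of a field of
definition of $W$. Since $m(W)>m_0$, some torsion $P$ therefore satisfies
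\[\sum_vw_v\log\Delta_v\geq h'm_0.\]

\emph{Lower bound for a degree.} Fix this $P$. Let $\ov G$ be the quotient of
$\ov E(F)$ by the submodule of sections vanishing on $W$. That submodule has
generic fibre $\theta E(F')_K$, so $G$ has rank $r$. By (\ref{slope}) and the
remarks following it,
\begin{equation}\label{low}
\adeg\ov G=\adeg\ov E(F)-\adeg\ov E(F')+\sum_vw_v\log\Delta_v\geq rc_A+h'm_0.
\end{equation}

\emph{Upper bound.} Suppose that every section of $F$ over $\ov k$ which vanishes
on $\Sigma$ vanishes on $W$. Then there are $x_1,\dots,x_r\in\Sigma$ such that,
after enlarging $K$, evaluation is an isomorphism $G_K\to\bigoplus x_i^*F$. Its
determinant has norm at most $1$ at the finite places.

At an infinite place, apply the mean value inequality on a ball of radius
$b^{-1/2}$ in the universal cover. It gives
$\|f(x)\|^2\leq C_1b^g\|f\|_{L^2}^2$ for every section $f$ of $F$. Here and below,
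$C_i$ depends only on $(A,L)$. By Hadamard's inequality, and because
$\hh_F=b\,\hh_L$,
\begin{equation}\label{up}
\adeg\ov G\leq r\Bigl(\frac b{40\lambda}+\frac12\log(C_1b^g)\Bigr).
\end{equation}

Combining (\ref{ranks}), (\ref{low}) and (\ref{up}), we find
\[\Bigl(m_0-\frac1{40}\Bigr)\frac b\lambda\leq C_2\log(2b).\]
This is false for $b=\lceil C_3\deg_LW\log(2\deg_LW)\rceil$ with $C_3$ large. For
this $b$, some section of $F$ vanishes on $\Sigma$ but not on $W$. Its divisor on
$W$ has degree $b\deg_LW$.\fin

\subsection{Examples}

\noindent\textbf{Proof of Proposition \ref{opt}\ }
Let $Y$ be a curve of genus $2$ whose Jacobian $J$ is of C.M. type. Embed $Y$ in
$J$ by a Weierstrass point, so that $\Theta=\mathcal O(Y)$ is symmetric. Let
$\omega_a^2$ be the self-intersection of the admissible dualizing sheaf of $Y$.
One has $\hh_\Theta(Y)=\frac12\omega_a^2$. This is the genus $2$ case of Zhang's
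formula \cite{Z1}; see also \cite{dJ2}, where the height is divided by
$2\deg_\Theta Y=4$. Since $\deg_\Theta J=2$, we get
\[c:=m(Y)=\omega_a^2/4.\]

Let $(B,L_B)$ be a C.M. pair of dimension $g-2$. For $b\geq1$ put
\[A=J\times B,\qquad L=\Theta\boxtimes L_B,\qquad W=[b]^{-1}(Y)\times B.\]
The curve $[b]^{-1}(Y)$ is smooth and ample, hence irreducible, and $g-s=2$. By
Lemma \ref{mahler}, $\hh_L(W)=c\deg_LA$. Moreover
$\deg_LW=\frac{2b^2}g\deg_LA$, and (\ref{zhang}) gives
\[\ess_L(W)\leq b^{-2}\,\ess_\Theta(Y)\leq c/b^2.\]
It remains to choose $Y$.

The curve $y^2+y=x^5$ has complex multiplication by $\Q(\zeta_5)$ and potentially
good reduction everywhere. Bost, Mestre and Moret-Bailly \cite{BMM} computed
$\omega_a^2=0.2152\ldots$, so $c=0.0538\ldots$

The Jacobian of $y^2=x^5-x$ is isogenous to $E^2$, where $E$ has complex
multiplication by $\mathbb Z[\sqrt{-2}]$. Take $B=E^{g-2}$. In genus $2$,
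$\omega_a^2$ is $\frac25$ times the weighted sum of Zhang's local invariants
$\varphi_v$ \cite[Corollary 1.3.3]{Z3}. The infinite places contribute
$0.519860\ldots$ \cite{Pio}. The curve has good reduction outside $2$, and its
Igusa invariants are
\[(J_2:J_4:J_6:J_8:J_{10})=(20:30:-20:-325:64).\]
By Liu \cite{Liu}, its stable reduction above $2$ consists of two elliptic curves
meeting at a node of thickness $\frac1{48}v(J_{10}^4J_8^{-5})=\frac12v(2)$. For
this reduction type $\varphi_v$ equals the thickness \cite{dJ1}. The places above
$2$ thus contribute $\frac12\log2$, and
\[c=\tfrac1{10}\bigl(0.519860\ldots+\tfrac12\log2\bigr)=0.0866\ldots\]
This proves the proposition.\fin

These hypersurfaces contain $J[b]\times B$, in which torsion points are dense. Its
degree is a fixed multiple of $b^4$, hence of $(\deg_LW)^2$. So only the logarithm
could be removed from the degree bound of Theorem \ref{count}.

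\begin{thebibliography}{99}
\small
\bibitem{Bost} J.-B. Bost, P\'eriodes et isog\'enies des vari\'et\'es
ab\'eliennes sur les corps de nombres, S\'eminaire Bourbaki 795,
\emph{Ast\'erisque} 237 (1996).
\bibitem{BGS} J.-B. Bost, H. Gillet, C. Soul\'e, Heights of projective varieties
and positive Green forms, \emph{J. Amer. Math. Soc.} 7 (1994).
\bibitem{BMM} J.-B. Bost, J.-F. Mestre, L. Moret-Bailly, Sur le calcul explicite
des ``classes de Chern'' des surfaces arithm\'etiques de genre 2,
\emph{Ast\'erisque} 183 (1990).
\bibitem{CLT} A. Chambert-Loir, A. Thuillier, Mesures de Mahler et
\'equidistribution logarithmique, \emph{Ann. Inst. Fourier} 59 (2009).
\bibitem{DP1} S. David, P. Philippon, Minorations des hauteurs normalis\'ees des
sous-vari\'et\'es de vari\'et\'es ab\'eliennes, \emph{Contemp. Math.} 210 (1998).
\bibitem{DP2} S. David, P. Philippon, Minorations des hauteurs normalis\'ees des
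sous-vari\'et\'es de vari\'et\'es ab\'eliennes II, \emph{Comment. Math. Helv.} 77
(2002).
\bibitem{Gal} A. Galateau, Une minoration du minimum essentiel sur les
vari\'et\'es ab\'eliennes, \emph{Comment. Math. Helv.} 85 (2010).
\bibitem{dJ1} R. de Jong, Admissible constants for genus 2 curves,
\emph{Bull. London Math. Soc.} 42 (2010).
\bibitem{dJ2} R. de Jong, N\'eron--Tate heights of cycles on Jacobians,
\emph{J. Algebraic Geom.} 27 (2018).
\bibitem{Lau} M. Laurent, Minoration de la hauteur de N\'eron--Tate,
\emph{Progr. Math.} 38 (1983).
\bibitem{Liu} Q. Liu, Courbes stables de genre 2 et leur sch\'ema de modules,
\emph{Math. Ann.} 295 (1993).
\bibitem{Mum} D. Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.
\bibitem{phi} P. Philippon, Sur des hauteurs alternatives III,
\emph{J. Math. Pures Appl.} 74 (1995).
\bibitem{Pio} B. Pioline, A theta lift representation for the Kawazumi--Zhang and
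Faltings invariants of genus-two Riemann surfaces, \emph{J. Number Theory} 163
(2016).
\bibitem{Rat} N. Ratazzi, Probl\`eme de Lehmer pour les hypersurfaces de
vari\'et\'es ab\'eliennes de type C.M., arXiv:math/0307095.
\bibitem{ST} J.-P. Serre, J. Tate, Good reduction of abelian varieties,
\emph{Ann. of Math.} 88 (1968).
\bibitem{W1} R. Wilms, On arithmetic intersection numbers on self-products of
curves, \emph{J. Algebraic Geom.} 31 (2022).
\bibitem{W2} R. Wilms, A uniform lower bound for the Zhang--Kawazumi invariant and
applications to the Bogomolov conjecture, arXiv:2609.35736.
\bibitem{YY} P. Yang, S.-T. Yau, Eigenvalues of the Laplacian of compact Riemann
surfaces and minimal submanifolds, \emph{Ann. Scuola Norm. Sup. Pisa} 7 (1980).
\bibitem{YZ} X. Yuan, S.-W. Zhang, The arithmetic Hodge index theorem for adelic
line bundles, \emph{Math. Ann.} 367 (2017).
\bibitem{Z1} S.-W. Zhang, Small points and adelic metrics,
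\emph{J. Algebraic Geom.} 4 (1995).
\bibitem{Z2} S.-W. Zhang, Equidistribution of small points on abelian varieties,
\emph{Ann. of Math.} 147 (1998).
\bibitem{Z3} S.-W. Zhang, Gross--Schoen cycles and dualising sheaves,
\emph{Invent. Math.} 179 (2010).
\end{thebibliography}

\end{document}
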